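# Absence of phase transitions in the dilute Fermi gas down to exponentially low temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a dilute three-dimensional Fermi gas with a repulsive interaction of range $R_0$, possibly a hard core, has no phase transition at temperatures $T\ge T_F\exp(-c/(k_FR_0))$. For the spin-polarized gas this holds for $T\ge T_F\exp(-c/(k_FR_0)^3)$. In this region the pressure is real analytic and all truncated correlations decay faster than any power. At low temperature the Green function is close to that of free fermions with a slightly displaced Fermi surface. We assume neither an ultraviolet cutoff nor smallness of the potential.

## 1. Introduction

The first terms in the low-density expansion of the energy and pressure of a repulsive Fermi gas are known rigorously. For particles with spin, the leading correction to the ideal gas was found in [LSS05, Sei06] and the Huang–Yang term in [GHNS25, CWZ25]. For the spin-polarized gas, Lauritsen and Seiringer [LS24a, LS24b] showed that the leading correction to the pressure is of order $a^3\rho^{8/3}$, with $a$ the $p$-wave scattering length.

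These results are variational. They determine the pressure up to an error, and so cannot tell which phase the gas is in. Even the existence of the density as the derivative of the pressure is left open in [Sei06, LS24b]. Convergent expansions that allow hard cores go back to Ginibre [Gin65], but they require small fugacity, where there is no Fermi sea. One expects the degenerate gas to be a normal Fermi liquid [Gal58] until pairing sets in at an exponentially small temperature [KL65].

Statements of this kind have been proved in two dimensions for weak interactions with an ultraviolet cutoff or on a lattice [DR00, BGM06]; see also [FKT04]. The sector counting used there fails in three dimensions, where partial results were obtained in [MR95, DMR01]. The dilute gas presents a second difficulty: its interaction is strong, and there is no expansion in powers of the potential.

We overcome both difficulties and show that a phase transition can occur only at temperatures
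$$
T\le T_F\,e^{-c/(R_0\rho^{1/3})}\quad\text{(with spin)},\qquad T\le T_F\,e^{-c/(R_0^3\rho)}\quad\text{(spin-polarized)}. \tag{1.1}
$$

### 1.1. Precise statement of results

Let $\Lambda$ be the three-dimensional torus of side $L$. Let $V:\mathbb R^3\to[0,\infty]$ be measurable, radial and supported in $|\mathbf x|\le R_0$. On the fermionic Fock space over $L^2(\Lambda;\mathbb C^q)$ consider
$$
H=\sum_i-\Delta_i+\sum_{i<j}V(\mathbf x_i-\mathbf x_j),
$$
defined for unbounded $V$ as the monotone limit for $\min\{V,n\}$. With $\mathcal N$ the number operator, the pressure is [Rob71]
$$
P(\beta,\mu)=\lim_{L\to\infty}\frac1{\beta L^3}\log\operatorname{Tr}e^{-\beta(H-\mu\mathcal N)} .
$$
Write $\langle\cdot\rangle_L$ for the Gibbs state. For $k\in\frac{2\pi}L\mathbb Z^3$ and $\omega\in\frac\pi\beta(2\mathbb Z+1)$, the Green function of one spin component is
$$
G_L(\omega,k)=\int_0^\beta e^{i\omega t}\big\langle e^{t(H-\mu\mathcal N)}a_ke^{-t(H-\mu\mathcal N)}a_k^*\big\rangle_L\,dt .
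$$
We measure the diluteness by
$$
\lambda=(k_0R_0)^\kappa,\qquad k_0^2=\max\{\mu,1/\beta\},\qquad \kappa=\begin{cases}3&q=1,\\1&q\ge2.\end{cases}
$$
If the fugacity is bounded away from zero, $k_0$ is comparable to the Fermi momentum of the free gas.

**Theorem 1.1.** *There are constants $c,C>0$, depending only on $q$, such that the following holds whenever*
$$
\lambda\log(2+\beta\mu_+)\le c. \tag{1.2}
$$

*(i) The pressure is real analytic in a neighbourhood of $(\beta,\mu)$.*

*(ii) Let $f_1,\dots,f_n\in C_c^\infty(\mathbb R^3;\mathbb C^q)$, and let $a_i^\#$ be the creation or annihilation operator of $f_i(\cdot-\mathbf x_i)$. For large $L$ the truncated expectations satisfy*
$$
|\langle a_1^\#;\dots;a_n^\#\rangle_L|\le C'\exp\big(-c'\operatorname{diam}\{\mathbf x_1,\dots,\mathbf x_n\}^{1/3}\big),
$$
*with $c',C'>0$ independent of $L$ and of the points. In particular there is no off-diagonal long-range order.*

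*(iii) If $\beta\mu\ge C$ and $L$ is large, there is $\mu_*$ with $|\mu_*-\mu|\le C\lambda\mu$ such that*
$$
\big|(-i\omega+k^2-\mu_*)\,G_L(\omega,k)-1\big|\le C\Big(\lambda\log(\beta\mu)+\mu R_0^2+\frac1{\beta\mu}\Big)
$$
*whenever $|-i\omega+k^2-\mu_*|\le\mu/8$.*

**Remark 1.2.** The potential enters only through its range. For hard spheres $R_0$ equals both the $s$-wave and the $p$-wave scattering length. Condition (1.2) holds at every fixed fugacity once the gas is dilute enough. Thus the density and the specific heat exist, and are analytic, in the regime of [LS24b].

**Remark 1.3 (The temperature scale).** The exponents in (1.1) have the order of magnitude that BCS theory predicts for an effectively attractive interaction. Our analysis near the Fermi surface does not use the sign of the effective interaction, so this is its natural limit. For repulsive $V$ the transition is expected at the still lower Kohn–Luttinger temperature, with $\lambda^{-2}$ in place of $\lambda^{-1}$ in the exponent. We do not reach that scale.

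#### 1.1.1. Two dimensions

**Theorem 1.4.** *Theorem 1.1 holds for the two-dimensional spin-polarized gas, hard discs included, with $\lambda=(k_0R_0)^2$.*

## 2. Overview of the proof

We first rewrite the gas exactly as a Grassmann integral with a small, quasi-local action. We then follow this action from the scale $R_0$ to the scale $1/k_0$, where its size is $\lambda$. Finally we integrate out the modes near the Fermi surface.

**Notation.** Constants $c,C$ depend only on $q$ unless indicated. We take $L$ large with all other parameters fixed, and $\mathfrak e_L$ denotes a term vanishing as $L\to\infty$.

### 2.1. Actions

We write $x=(t,\mathbf x)$, $p=(\omega,k)$ and $\mathbb T=[0,\beta)\times\Lambda$. The Grassmann fields $\psi^\pm(x)$ have $q$ components, and on $\mathbb T$ they are antiperiodic in time. Let $\Psi$ stand for any component of $\psi^\pm$ or of its first derivatives. An *action* on $\mathbb R^4$ or $\mathbb T$ is a sum
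$$
W=\sum_{n=2,4,\dots}\int\Psi(x_1)\cdots\Psi(x_n)\,dw_n
$$
with complex measures $w_n$, each term containing equally many $\psi^+$ and $\psi^-$. On $\mathbb T$ we also allow a constant term, which is not counted in the norms. Actions defining the same alternating forms on smooth functions are identified.

Given a weight $\varpi$, set
$$
\|w_n\|=\inf\ \max_i\sup_\square\int_{x_i\in\square}\varpi(x_1,\dots,x_n)\,d|w_n|,\qquad \|W\|_h=\sum_{n\ge2}h^n\|w_n\|.
$$
Here $\square$ runs over unit cubes and the infimum is over representatives. We call $h$ the radius. Our weights are $\exp(a\operatorname{diam}^{1/3})$ and $\exp(a\operatorname{St})$, where $\operatorname{St}$ is the length of the shortest connected set containing the points. Both are increasing in the set of points and submultiplicative on overlapping sets.

An action on $\mathbb R^4$ is *symmetric* if it is real and invariant under Euclidean motions of $\mathbb R^3$, under $U(q)$, and under time translation by $\beta/N$ for some integer $N\ge\beta$. We always represent it by measures invariant under these translations. Its periodization $W^{\rm per}$ is obtained by inserting fields on $\mathbb T$ and restricting $x_1$ to a fundamental domain.

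An action is *causal* if its kernels, as distributions, are supported where the earliest time is attained by at least two fields $\psi^-$. A causal action has no quadratic part.

We denote by $\mu_g*$ the Gaussian convolution with covariance $\langle\psi^-(x)\psi^+(y)\rangle=g(x-y)$, and we specify $g$ by its Fourier symbol.

### 2.2. Removing the hard core

Choose $\tau>0$ with $\beta/\tau\in\mathbb N$, and use units in which $\tau=1$. For complex $z=(\vartheta,m)$ near $z_0=(1,\mu)$ let
$$
Z(z)=\operatorname{Tr}\big(e^{-\vartheta H+m\mathcal N}\big)^\beta,\qquad E_z=-i\omega+\vartheta k^2-m,
$$
and let $Z_0(z)$ be the value for $V=0$.

Fix a smooth $\chi$ with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$, and put
$$
X(E)=-\int\chi'(t)e^{-tE}dt,\qquad C_z=X(E_z)/E_z .
$$
Thus $C_z$ is the free Green function minus the antiperiodization of $1_{t>0}\,\chi(t)e^{t(\vartheta\Delta+m)}$. At integer times the free Green function is $S_z=\mathbb 1+C_z$, where annihilation operators stand to the left at equal times.

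An action on $\mathbb T$ depending on $z$ is *regular* if it is analytic in an $L$-independent neighbourhood of $z_0$, with its norm and its constant term per volume bounded there uniformly in $L$. By Cauchy's estimate, it is then arbitrarily close to its value at $z_0$ on a smaller such neighbourhood.

**Proposition 2.1.** *Let $h,\delta_0>0$. Suppose $\tau/R_0^2$ is large enough, depending on $h,\delta_0,q$, and that $\mu\le2$ and $\beta\ge C$ in the above units. Then there is an action $W_0^{\mathbb T}(z)$, regular for the radius $h$ and the weight $e^{\operatorname{St}}$, such that the unnormalized time-ordered correlations at integer times have the generating function*
$$
Z_0(z)\,e^{(\eta^+,S_z\eta^-)}\,\mathcal Z(S_z\eta),\qquad \mathcal Z=\mu_{C_z}*e^{W_0^{\mathbb T}(z)} . \tag{2.1}
$$
*In particular $Z(z)=Z_0(z)\mathcal Z(0)$. Moreover, there is a symmetric causal action $W_0$ on $\mathbb R^4$ with*
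$$
\|W_0\|_h\le\delta_0,\qquad \|W_0^{\mathbb T}(z_0)-W_0^{\rm per}\|_h\le e^{-c\beta},
$$
*for the weights $e^{2\operatorname{St}}$ and $e^{\operatorname{St}}$ respectively.*

**Proposition 2.2.** *There are constants $\sigma,h_0>1$ such that for every sufficiently small $\delta>0$ there is $\tau_*=C_\delta R_0^2$ with the following property. Let $\tau\ge\tau_*$ and $J\in\mathbb N$. Use units in which $\tau\sigma^{2J}=1$, and suppose that in these units $\mu\le2$ and $\beta\ge C_\delta$. Put $h=h_0\sigma^{\kappa J/2}$.*

*Then $\mathcal Z=\mu_{C_z}*e^{W_J^{\mathbb T}(z)}$ with $W_J^{\mathbb T}$ regular for the radius $4h$. There is a symmetric causal action $W_J$ such that, for the same weights as before,*
$$
\|W_J\|_{4h}\le\delta h^2,\qquad\|W_J^{\mathbb T}(z_0)-W_J^{\rm per}\|_{4h}\le h^2e^{-c\beta^{1/3}} . \tag{2.2}
$$

### 2.3. The Fermi surface

Let $\mu_*\in[\frac12,3]$ and $E=-i\omega+k^2-\mu_*$. Fix a function $0\le K\le1$ of Gevrey class $2$ with $K=1$ on $[0,\frac14]$ and $K=0$ on $[\frac12,\infty)$. Define $K_t=K(e^t|E|)$.

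**Proposition 2.3.** *Let $\beta\ge C$ and $\varepsilon\log\beta\le c$. Let $W$ be symmetric, with $\|w_2\|\le\varepsilon$ and $\|w_n\|\le\varepsilon^{n/2-1}$ for $n\ge4$, for the weight $\exp(\operatorname{diam}^{1/3})$. For $L\ge L_0(\beta,\varepsilon)$ there is a real $\nu$, continuous in $(W,\mu_*)$ and with $|\nu|\le C\varepsilon$, such that the following holds.*

*For every action $\mathcal E$ on $\mathbb T$ without constant term and with $\varepsilon\|\mathcal E\|_{\varepsilon^{-1/2}}\le\beta^{-40}$,*
$$
\mu_{K_0^2/E}*\exp\Big(W^{\rm per}+\nu\int\psi^+\psi^-+\mathcal E\Big)=e^{\mathcal W}.
$$
*The action $\mathcal W$ is analytic in $\mathcal E$. Its constant term per volume, and its norm for the radius $\beta^{-10}$ and the weight $\exp(c(\operatorname{diam}/\beta^2)^{1/3})$, are bounded uniformly in $L$. The value $\Sigma(p)$ of its quadratic part on normalized plane waves satisfies*
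$$
|\Sigma(p)|\le C(\varepsilon\log\beta+\beta^{-1})|E(p)|\qquad\text{for }|E(p)|\le\tfrac14 . \tag{2.3}
$$

The proof uses no sectors. We realize Grassmann variables as creation operators and estimate perturbation theory in operator norm up to an order $M\sim\log\beta$. The terms of order $j\le M$ have size $(C\varepsilon M)^j$. A polynomial change of variables then removes these orders from the integral. What remains is smaller than a high power of $1/\beta$, and a cluster expansion on blocks of side $\beta^2$ converges.

### 2.4. Proof of Theorem 1.1

We also use the standard Lemma 3.1 below, which constructs $\mathsf R_gW=\log\mu_g*e^W$ in terms of constants $\alpha,\gamma$ of the covariance $g$. Let $B$ be a large constant. We first show that $\mathcal Z$ is the exponential of a regular action, for some radius and some weight $\exp(a\operatorname{diam}^{1/3})$.

*The case $\beta\mu\le2B$.* Take $\tau\in[\tau_*,2\tau_*]$, and choose $J$ such that $\beta\in[B,\sigma^2B]$ in the units of Proposition 2.2. Then $\mu\le2$ and $h^{-2}\le C_B\lambda$.

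At the Matsubara frequencies, $C_z$ is analytic in $k$ in a strip of width $c/\beta$. Hence $\alpha,\gamma\le\beta^C$ for the weight $\exp((\operatorname{diam}/\beta)^{1/3})$. Since $W_J$ has no quadratic part, (2.2) gives
$$
\|W_J^{\mathbb T}(z_0)\|_{4\gamma}\le C\gamma^4h^{-2}+C\gamma^2e^{-c\beta^{1/3}} .
$$
For $B$ large and then $\lambda$ small, Lemma 3.1 applies and proves the claim.

*The case $\beta\mu>2B$.* Choose $\tau\in[\tau_*,2\sigma^2\tau_*]$ and $J$ such that $\mu\in[1,2]$ in the new units. Then $\beta\ge B$ and $\varepsilon:=h^{-2}\le C\lambda$. For $|\mu_*-\mu|\le\frac1{10}$ set
$$
\nu_z=\mu-\mu_*+K_{-1}\,(E_{z_0}-E_z),\qquad \mathcal C=\frac{K_0^2}{E},\qquad g_z=C_z-\frac{\mathcal C}{1-\nu_z\mathcal C}.
$$
Where $|E|\le\frac14$ we have $g_z=(X(E_z)-1)/E_z$, which is entire. Elsewhere the denominators stay away from zero. So $g_z$ is a rapidly decreasing Gevrey symbol, and its kernel and the derivatives of that kernel decay like $e^{-c\sqrt{|x|}}$, uniformly in $\beta$.

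For $\delta$ small we apply Lemma 3.1 with the radii $h$ and $\gamma$. It shows that $W=\mathsf R_{g_{z_0}}W_J$ satisfies the hypotheses of Proposition 2.3. For $B$ large and $z$ near $z_0$, so does the non-constant part of
$$
\mathcal E(z)=\mathsf R_{g_z}W_J^{\mathbb T}(z)-W^{\rm per}+\int\psi^+(\nu_z-\nu_{z_0})\psi^- .
$$
The number $\nu$ of Proposition 2.3 is continuous in $\mu_*$ and is $O(\varepsilon)$. By the intermediate value theorem we can choose $\mu_*$ with $\mu-\mu_*=\nu$. Completing the square gives
$$
\mathcal Z(\varphi)=N(z)\exp\Big(-\int\varphi^+\nu_z(1-\nu_z\mathcal C)\varphi^-+\mathcal W\big((1-\nu_z\mathcal C)\varphi\big)\Big). \tag{2.4}
$$
Here $N(z)$ is $\det(1-\nu_z\mathcal C)^{-1}$ times the exponential of the constant term of $\mathcal E(z)$. Since $|\omega|\ge\pi/\beta$, the function $L^{-3}\log N(z)$ is analytic and bounded near $z_0$, uniformly in $L$. For the same reason, the kernel of $\nu_z\mathcal C$ decays like $e^{-c\sqrt{|x|/\beta}}$. This proves the claim.

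*Proof of (i).* The functions $L^{-3}\log Z(z)$ are analytic and uniformly bounded near $z_0$, and they converge at real points. Vitali's theorem applies.

*Proof of (ii).* By (2.1), a truncated correlation is a kernel of $\log\mathcal Z$ evaluated on the functions $S_{z_0}f_i(\cdot-\mathbf x_i)$, plus a free term if $n=2$. We interpolate these functions smoothly between the times in $\tau\mathbb Z$. They and their first derivatives decay exponentially away from $\mathbf x_i$, so the weighted bound on $\log\mathcal Z$ gives (ii).

*Proof of (iii).* We are in the second case, in whose units $\tau\le C\mu R_0^2$. Let $G^\tau$ be the left Riemann sum for $G_L$ with step $\tau$. Its free value is $s=\tau/(1-e^{-\tau E_{z_0}})$, where $E_{z_0}=E-\nu$. By (2.1) and (2.4), for $|E|\le\frac14$,
$$
G^\tau=s+s^2\Big(-\nu\frac{E_{z_0}}E+\frac{E_{z_0}^2}{E^2}\Sigma\Big)=\frac1E+\frac\Sigma{E^2}+O\Big(\frac\tau{|E|}\Big).
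$$
The expectation in the definition of $G_L$ is a convex function of $t$ with values in $[0,1]$, so its total variation is at most $2$. Replacing it by a step function gives $G_L=(1+O(\tau))G^\tau+O(\tau)$. Now (2.3) yields (iii). ∎

*Structure of the paper.* Section 3 collects four tools. Propositions 2.1 and 2.2 are proved in Sections 4 and 5. Section 6 bounds perturbation theory near the Fermi surface, and Section 7 completes the proof of Proposition 2.3. Appendix A treats two dimensions.

## 3. Preliminaries

### 3.1. The tree expansion

For a covariance $g$ with symbol $\hat g$ let $\gamma^2=C\int(1+|p|^2)|\hat g|$, with the normalized sum in place of the integral on $\mathbb T$. Let
$$
\alpha=\sup_\square\sum_{\square'}\ \sup_{x\in\square,\,y\in\square'}\varpi(x,y)\max_{|j|\le2}|\partial^jg(x-y)|,
$$
where $\square'$ runs over a covering by unit cubes with bounded overlap.

**Lemma 3.1.** *If $h\ge\gamma$ and $\alpha\|W\|_{4h}\le ch^2$, then $\mathsf R_gW=\log\mu_g*e^W$ exists and*
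$$
\|\mathsf R_gW\|_h\le2\|W\|_{4h},\qquad\|\mathsf R_gW-\mu_g*W\|_h\le C\alpha h^{-2}\|W\|_{4h}^2 .
$$
*The constant term changes by at most $C\|W\|_{4h}$ per unit volume; on $\mathbb R^4$ it is omitted. The result is analytic in $W$ and in any parameter on which $g$ depends analytically.*

*Suppose in addition that $W$ is symmetric, that $\varpi\ge c\exp(\operatorname{diam}^{1/3})$, and that the hypotheses hold for the weight $\varpi^2$. Then, for the weight $\varpi$,*
$$
\|\mathsf R_g(W^{\rm per})-(\mathsf R_gW)^{\rm per}\|_h\le C_gh^2e^{-c\beta^{1/3}}.
$$

*Proof.* We use the Battle–Brydges–Federbush formula [Les87, GMR21]. It writes the truncated expectation of $k$ monomials as a sum over trees of lines $g$ joining them. Each tree is multiplied by an average of Gram determinants, bounded by $\gamma$ to the number of remaining fields.

There are $(k-2)!/\prod_i(d_i-1)!$ trees with degrees $d_i$. At a vertex with $n$ fields, the tree lines can be attached in $d!\binom nd$ ways. Each other field is either external or in the determinant. Moreover,
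$$
\sum_d d\binom nd h^d(h+\gamma)^{n-d}\le(\tfrac72h)^n .
$$
Integrating along the tree, the term of order $k$ therefore has norm at most $(C\alpha h^{-2})^{k-1}\|W\|_{4h}^k$. This proves the first part.

For the second part, unfold the tree lines on $\mathbb T$ to $\mathbb R^4$. The two expansions then differ only in that one has the periodized $g$ in its determinants. Configurations of diameter at least $\beta/2$ are controlled by the extra factor $\varpi$. For the others, the entries of the determinants differ by at most $C_ge^{-c\beta^{1/3}}$. Interpolating linearly between the two covariances costs the square of the number of fields, which is absorbed since $\frac72<4$. ∎

### 3.2. Cluster expansions

We use the following standard facts [KP86, Bry86]. They are proved by majorization, so they hold for activities in a commutative Banach algebra. Below, $X$ and $Y$ are finite sets of cells $\Delta$ of a cubic lattice.

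**(P1)** Let $K(X)$ be defined for connected $X$, with $\|K(X)\|\le\delta^{|X|}$. Given $a$, if $\delta$ is small, then the sum of $\prod_iK(X_i)$ over families of mutually non-touching sets equals $\exp\sum_YL(Y)$. Here $Y$ is connected, $L(Y)$ depends analytically on the $K(X)$ with $X\subset Y$ and on no others, and
$$\sum_{Y\ni\Delta}e^{a|Y|}\|L(Y)\|\le C_a\delta.$$

**(P2)** Let $\mathbb E$ be a contractive expectation that factorizes over disjoint sets of cells. Let $R_X$ be commuting elements localized in $X$. Suppose that
$$
\delta=\sup_\Delta\sum_{X\ni\Delta}e^{3|X|+(\operatorname{diam}X)^{1/3}}\|R_X\|
$$
is small. Then $\mathbb E\exp\sum_XR_X=\exp\sum_YL(Y)$, where $L(Y)$ depends analytically on the $R_X$ with $X\subset Y$ and on no others, and
$$\sum_{Y\ni\Delta}e^{(\operatorname{diam}Y)^{1/3}}\|L(Y)\|\le C\delta.$$

### 3.3. A determinant bound for the interacting heat kernel

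For $V=0$ the next lemma is Gram's inequality. We prove it in general by the method of Gross [Gro75], using that the map $f\mapsto|f|^{p/2}\operatorname{sgn}f$ preserves antisymmetry.

**Lemma 3.2.** *Let $Y$ be open in $\mathbb R^3$ or $\Lambda$. Let $H_n^Y$ be the $n$-particle Hamiltonian on $Y^n$, with Dirichlet conditions and without statistics. Divide the particles into $q$ classes, and let $\mathfrak S$ be the group of permutations preserving the classes. For $\vartheta\ge1$,*
$$
\Big|\sum_{\pi\in\mathfrak S}\operatorname{sgn}(\pi)\,e^{-\vartheta H_n^Y}(\mathbf x;\pi\mathbf y)\Big|\le C^n\quad\text{a.e.}
$$

*Proof.* By monotone convergence we may assume that $V$ is bounded. We claim that every real, normalized, $\mathfrak S$-antisymmetric function $g$ satisfies, for $0<b\le1$,
$$
\int g^2\log g^2\le b\|\nabla g\|_2^2+Cn(1+|\log b|)-\log n!. \tag{3.1}
$$
Extend $g$ by zero and divide space into cubes of side $\ell$, comparable to a small multiple of $\sqrt b$. Let $Q$ be a product of $n$ such cubes and $m_Q=\int_Qg^2$. The logarithmic Sobolev inequality on a product of intervals gives
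$$
\int_Qg^2\log g^2\le m_Q\log(m_Q\ell^{-3n})+C\ell^2\int_Q|\nabla g|^2 .
$$
Let $n_j$ be the occupation numbers of $Q$, where $j$ labels a cube and a class. By symmetry,
$$m_Q\le\prod_jn_j!/|\mathfrak S|\le q^n\prod_jn_j!/n!.$$
Filling the lowest Neumann levels gives
$$
\ell^2\int_Q|\nabla g|^2\ge c\,m_Q\sum_j(n_j-1)_+^{5/3}\ge c\,m_Q\sum_j\log n_j!.
$$
Summing over $Q$ proves (3.1).

Let $f$ be real and antisymmetric, $f_s=e^{-sH_n^Y}f$, and $p(s)=(\frac12-s)^{-1}$. Let $g$ be the normalization of $|f_s|^{p/2}\operatorname{sgn}f_s$. Since $V\ge0$ and $p'=p^2$,
$$
\frac d{ds}\log\|f_s\|_{p(s)}\le\int g^2\log g^2-\frac{4(p-1)}{p^2}\|\nabla g\|_2^2 .
$$
Apply (3.1) with $b=4(p-1)/p^2$ and integrate over $0\le s<\frac12$. We obtain $\|f_{1/2}\|_\infty\le C^n(n!)^{-1/2}\|f\|_2$. By duality, $e^{-\vartheta H_n^Y}$ times the antisymmetrizing projection has a kernel bounded by $C^{2n}/n!$. Multiplying by $|\mathfrak S|\le n!$ finishes the proof. ∎

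### 3.4. A Poincaré inequality for odd elements

A *test algebra* is a Grassmann algebra with finitely many generators $\theta_i$, realized as creation operators on a Fock space and equipped with the operator norm. The generators are divided into groups $G$, with weights $r_G\ge1$. Matrices with entries in the algebra also carry the operator norm.

For such a matrix $F$ let $D_GF=(\partial_{\theta_i}F)_{i\in G}$, with $i$ regarded as an additional column index. For a multi-index $k=(k_G)$ let $D^k=\prod_GD_G^{k_G}$. For any norm $N$ that allows additional column indices, define
$$
N^\sharp(F)=\sum_k\frac{r^k}{k!}\,N(D^kF).
$$
This is modelled on the $T_\phi$-seminorms of [BS15]. By Leibniz's rule, an inequality $N_1(FF')\le CN_2(F)N_3(F')$ for matrices with entries of fixed parity implies the same inequality for the $\sharp$-norms. For a family $\phi(x)$ we write $\|\phi\|_\infty=\sup_x\|\phi(x)\|$.

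**Lemma 3.3.** *If each $\phi(x)$ is odd and has degree at most $r_G^2$ in each group $G$, then*
$$
\|\phi\|_\infty^\sharp\le2\sum_Gr_G\|D_G\phi\|_\infty^\sharp .
$$

*Proof.* For odd $F$, normal ordering $F^*F$ gives
$$
F^*F+FF^*=\sum_{I\ne\emptyset}(-1)^{|I|+1}(\partial_IF)(\partial_IF)^*,
$$
where $I$ runs over sets of generators. Hence $\|F\|\le\sum_{k\ne0}\|D^kF\|/\sqrt{k!}$.

Only terms with $k_G\le r_G^2$ contribute, and for these $1/\sqrt{k!}\le r^k/k!$. So the term $k=0$ of $\|\phi\|^\sharp_\infty$ is at most the sum of the others. That sum is at most
$$\sum_k|k|\frac{r^k}{k!}\|D^k\phi\|_\infty=\sum_Gr_G\|D_G\phi\|_\infty^\sharp.\qquad∎$$

Anticommutators of odd operators are used in a related way in [CHN24, GHNS25]. For $L^p$ Poincaré inequalities in the CAR algebra, see [BL08].

## 4. Integrating out the hard core

We prove Proposition 2.1. Separating free from colliding particles goes back to Lee and Yang [LY59], and the use of Brownian paths to [Gin65]. In our units the range $R_0$ is as small as we wish.

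### 4.1. The representation

For $F=\sum_n\frac1{n!}\int F_n\,\psi\cdots\psi$ with antisymmetric functions $F_n$, put
$$
\|F\|_{1,h}=\sum_{n\ge0}\frac{h^n}{n!}\|F_n\|_1,\qquad\|F\|_{2,h}^2=\sum_{n\ge0}\frac{h^{2n}}{n!}\|F_n\|_2^2 .
$$
The first is an algebra norm. The second is a Fock space norm and satisfies $\|FF'\|_{2,h}\le\|F\|_{2,\sqrt2h}\|F'\|_{2,\sqrt2h}$. If the variables range over a set of measure $v$, then Cauchy–Schwarz gives
$$
\|F\|_{1,h}\le e^{v/2}\|F\|_{2,h}. \tag{4.1}
$$

Write the coherent state kernel of $e^{-\vartheta H^Y+m\mathcal N}$ as $\exp\big((\psi^+,e^{\vartheta\Delta^Y+m}\psi^-)\big)\,F^Y$. For real $\vartheta$, the Feynman–Kac formula gives
$$
F^Y=\sum_{n\ge0}\frac{e^{mn}}{n!}\int_{\mathsf b_i\subset Y}\prod_{i=1}^n\Big[d\mathsf b_i\ \psi^+(\mathsf b_i(\vartheta))\cdot\psi^-(\mathsf b_i(0))\Big]\sum_{I\subset[n]}(-1)^{n-|I|}e^{-V_I}. \tag{4.2}
$$
Here $d\mathsf b$ is Wiener measure with the starting point integrated, and $V_I=\sum_{i<j\in I}\int_0^\vartheta V(\mathsf b_i-\mathsf b_j)$. The sum over $I$ has modulus at most $2^n$. It vanishes unless every path comes within distance $R_0$ of another at some time.

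For elements $F_0,\dots,F_{\beta-1}$ define
$$
[F_t](\psi)=\int d\mu_{\mathbb 1}(\xi)\prod_tF_t(\psi^+_{t+1}+\xi^+_{t+1},\,\psi^-_t+\xi^-_t).
$$
Different factors depend on different variables. In an orthonormal basis the integral is, up to signs, a cyclic contraction of $\beta\ge2$ tensors. It is bounded by the product of their Hilbert–Schmidt norms, so
$$
\|[F_t]\|_{2,h}\le\prod_t\|F_t\|_{2,\sqrt{1+h^2}}. \tag{4.3}
$$

Compress each factor $e^{-\vartheta H+m\mathcal N}$ to finitely many Fourier modes. The coherent state formula expresses the trace as $Z_0$ times the integral of $\prod_tF^\Lambda(\psi^+_{t+1},\psi^-_t)$ with covariance $S_z=\mathbb 1+C_z$. Sources shift the fields by $S_z\eta$.

The norms $\|F^\Lambda\|_{2,h}$ are finite for all $h$; see the end of the next proof. By (4.1), (4.3) and Gram's inequality for $C_z$, the compression can therefore be removed. This gives (2.1) with $[F^\Lambda]$ in place of $e^{W_0^{\mathbb T}}$.

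### 4.2. Polymers

Divide space into cubic cells of side between $1$ and $2$. We identify a set of cells with the interior of its union, and define
$$
\widetilde F^X=\sum_{Y\subset X}(-1)^{|X\setminus Y|}F^Y .
$$
This is (4.2) restricted to families of paths that meet exactly the closed cells of $X$.

**Lemma 4.1.** *Let $h,\delta>0$. If $R_0$ is small enough, then $\|\widetilde F^X\|_{2,h}\le\delta^{|X|}$ for all $X$, for $\operatorname{Re}m\le3$, and for $\vartheta$ in a fixed complex disc around $1$.*

*Proof.* First let $\vartheta\in[1,2]$. Let $N(\mathsf b)$ be one plus the number of successive exits of $\mathsf b$ from unit balls. It has all exponential moments, and $\mathsf b$ meets at most $CN(\mathsf b)$ cells. For any $a>0$, the constraint on the cells is therefore bounded by $e^{-a|X|}\prod_ie^{CaN(\mathsf b_i)}$.

The graph of pairs of paths that come within distance $R_0$ has no isolated vertex. Hence it has a spanning forest of stars, each with at least one leaf. Summing over such forests gives
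$$
\|\widetilde F^X\|_{1,h}\le e^{-a|X|}\exp\Big(8|X|\,\mathbf E\big[\varrho(\mathsf b)(e^{v(\mathsf b)}-1)\big]\Big),
$$
where
$$
\varrho(\mathsf b)=Ch^2e^{CaN(\mathsf b)},\qquad v(\mathsf b)=\mathbf E'\Big[\varrho(\mathsf b')\,\big|\{\mathbf y:\operatorname{dist}(\mathbf y,\operatorname{range}(\mathsf b-\mathsf b'))\le R_0\}\big|\Big].
$$
The expectations are over independent Brownian motions starting at $0$.

For $R_0\le1$ the volume in $v$ is at most $C(N(\mathsf b)+N(\mathsf b'))$, so $v(\mathsf b)\le C_{a,h}N(\mathsf b)$. The range of a Brownian motion has measure zero, so $v\to0$ almost surely as $R_0\to0$. By dominated convergence, $\|\widetilde F^X\|_{1,h}\le e^{-(a-1)|X|}$ for small $R_0$.

Apply Lemma 3.2 to $V$ and to $0$. It shows that the antisymmetric kernel of degree $n$ of $F^Y$ is pointwise at most $C^n$. Hence
$$
\|\widetilde F^X\|_{2,h}^2\le2^{|X|}\|\widetilde F^X\|_{1,Ch^2},
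$$
which proves the bound for $\vartheta\in[1,2]$.

Now let $\operatorname{Re}\vartheta\ge\frac12$. The squared $(2,h)$-norm of the coherent state kernel is at most
$$\operatorname{Tr}\,(Ch^4)^{\mathcal N}e^{-H^Y}\le e^{C_h|Y|},$$
because $V\ge0$. The same bound holds for the inverse of the free factor. Hence $\|\widetilde F^X\|_{2,h}\le C_h^{|X|}$ on this half-plane. Since $\log\|\widetilde F^X\|_{2,h}$ is subharmonic in $\vartheta$, the two-constants theorem gives the bound $(C_h\delta)^{|X|/2}$ on a fixed disc around $1$. As $\delta$ is arbitrary, the lemma follows. ∎

*Proof of Proposition 2.1.* For a set $X=(X_t)$ of space-time cells let $K(X)=[\widetilde F^{X_t}]$. Then $[F^\Lambda]=\sum_XK(X)$. The activity factorizes over connected components, because $R_0<1$ and the covariance $\mathbb 1$ only pairs fields at the same point.

By (4.1), (4.3) and Lemma 4.1, we have $\|K(X)\|_{1,h}\le\delta^{|X|}$ for any prescribed $h$ and $\delta$. Now (P1) defines $W_0^{\mathbb T}=\sum_YL(Y)$, and in the same way an action $W_0$ on $\mathbb R^4$ at $z=z_0$. For $n$ points in a connected $Y$ we have $\operatorname{St}\le C(|Y|+n)$. This gives the norm bounds and regularity.

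Clusters with $|Y|<\beta/4$ lift from $\mathbb T$ to $\mathbb R^4$ with unchanged activities. The others contribute at most $e^{-c\beta}$. This gives the comparison with $W_0^{\rm per}$.

On $\mathbb R^4$, the earliest non-empty time slice of $X$ contributes at least two fields $\psi^-$, and these cannot be contracted. So each $K(X)$ is causal, and hence so is $W_0$.

Finally, confine the paths to a large ball and use finitely many time slices. The logarithm of the resulting $[F]$ does not refer to the cells. For every placement of the cells it has the above expansion with the same bounds, and clusters inside the ball are unchanged. Letting the ball and the time interval grow shows that $W_0$ does not depend on the cells. Thus it is symmetric. ∎

## 5. From the range of the potential to the Fermi scale

Let $\mathsf D_s$ be the substitution $\psi(t,\mathbf x)\mapsto s^{-3/2}\psi(t/s^2,\mathbf x/s)$.

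**Lemma 5.1.** *For $s\ge20$ and either of the weights $e^{\operatorname{St}}$ and $e^{2\operatorname{St}}$,*
$$
\|\mathsf D_sw_n\|\le C_0^n\,s^{4-n}\,s^{-\kappa(n/2-1)}\|w_n\| .
$$

*Proof.* A unit cube is the image of at most $Cs^5$ unit cubes. This gives the factor $Cs^{5-3n/2}$, which is the claim for $\kappa=1$.

For $q=1$ we use the Pauli principle before dilating. Order the undifferentiated fields $\psi^+$ along a path of length at most $2\operatorname{St}$, and write their product as
$$
\psi^+(x_1)\prod_{i\ge2}\big(\psi^+(x_i)-\psi^+(x_{i-1})\big).
$$
Express each difference as a line integral of a derivative. Do the same for $\psi^-$.

The product of the lengths of all segments is at most $C^ne^{\operatorname{St}/2}$. The new points have $\operatorname{St}$ at most five times the old value, and after dilation at most a quarter of it. The unused part of the weight controls the displacement of the point fixed in $\square$.

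Now at least $n-2$ fields carry a derivative, and each gains a factor $s^{-1}$. The total factor is $C^ns^{7-5n/2}$, as claimed. ∎

*Proof of Proposition 2.2.* Fix $\sigma\ge20$ with $(4C_0)^n\sigma^{4-n}\le\frac14$ for all $n\ge6$. Write $C_z=g+X(\sigma^2E_z)/E_z$, where
$$
g(t,\cdot)=1_{t>0}\,\big(\chi(t/\sigma^2)-\chi(t)\big)\,e^{t(\vartheta\Delta+m)} .
$$
Under $\mathsf D_\sigma$ the second summand becomes $C_z$ in the new units. We therefore define $W_{j+1}=\mathsf D_\sigma\mathsf R_gW_j$, and $W_{j+1}^{\mathbb T}$ likewise. As long as $\operatorname{Re}m\le3$, the constants $\alpha,\gamma$ of $g$ are bounded in terms of $\sigma$.

The step preserves symmetry. It also preserves causality: $g$ contracts a field $\psi^-$ only with a strictly earlier $\psi^+$, so the earliest fields $\psi^-$ in any Feynman graph remain external.

Let $h_j=h_0\sigma^{\kappa j/2}$ and $[W]_j=h_j^{-2}\|W\|_{4h_j}$. Suppose that $[W_i]_i\le\delta$ for $i\le j$. By Lemmas 3.1 and 5.1, the terms of degree at least $6$ contribute at most $\delta/2$ to $[W_{j+1}]_{j+1}$.

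For the quartic term we use
$$
W_{j+1}=\mathsf D_{\sigma^{j+1}}W_0+\sum_{i\le j}\mathsf D_{\sigma^{j+1-i}}(\mathsf R_gW_i-W_i).
$$
The quartic part of $\mathsf R_gW_i-W_i$ comes from terms of degree at least $6$ or of order at least two. By Lemma 3.1 with radius $\gamma$, its norm is at most $C_\sigma\delta h_i^{-4}$. So the quartic term contributes at most
$$C[W_0]_0+C_\sigma\delta\sum_ih_i^{-2}$$
to $[W_{j+1}]_{j+1}$. This is at most $\delta/2$ if we take $h_0$ large and then $\tau_*$ large in Proposition 2.1. The first bound in (2.2) follows by induction.

Let $e_j=[W_j^{\mathbb T}(z_0)-W_j^{\rm per}]_j$, and let $\beta_j=\sigma^{2(J-j)}\beta$ be the time period at step $j$. As long as $e_j\le\delta$, Lemmas 3.1 and 5.1 and Cauchy's estimate give
$$
e_{j+1}\le C_\sigma e_j+C_\sigma e^{-c\beta_j^{1/3}} .
$$
For large $\beta$ this yields $e_j\le e^{-c\beta^{1/3}}$ for all $j\le J$, with a smaller $c$. Each of the finitely many steps preserves regularity. ∎

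## 6. Perturbation theory near the Fermi surface

We now work under the assumptions of Proposition 2.3. Put $t_*=\log\beta$, so that $K_{t_*}=0$ on $\mathbb T$. Put $M=\lceil C_1\log\beta\rceil$, where $C_1\ge1$ is fixed in Section 7. The constants in this section do not depend on $C_1$. Throughout, $\ell=e^t$.

### 6.1. The flow equation

Let $W^{(n)}$ be the part of degree $n$ of $W^{\rm per}$. For a parameter $u$ define
$$
W_u=uW^{(2)}+\sum_{n\ge4}u^{n/2-1}W^{(n)}+\nu(u)\int\psi^+\psi^-,\qquad\nu(u)=\sum_{j=1}^M\nu_ju^j .
$$
Let $U_0$ be obtained by replacing $\psi$ with $K_{-1}\psi$ in each $W^{(n)}$. This does not change the value on fields with spectrum in $\operatorname{supp}K_0$. It turns the measures into smooth kernels without derivative fields, at a cost $C^n$.

As a formal power series in $u$, let
$$
U_t=\log\mu_{(K_0^2-K_t^2)/E}*e^{U_0}.
$$
Its coefficient of order $j$ has degree at most $2j+2$. Its antisymmetric kernels $w_n(t)$ obey Polchinski's equation [Pol84, Sal98]. With $\dot{\mathcal C}=2K_t\dot K_t/E$, this reads
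$$
\dot w_n=\pm\binom{n+2}2\langle\dot{\mathcal C},w_{n+2}\rangle+\frac12\sum_{n_1+n_2=n+2}\pm\,n_1n_2\operatorname{Alt}\big(w_{n_1}\dot{\mathcal C}\,w_{n_2}\big). \tag{6.1}
$$
We call these the loop term and the tree terms.

Write the quadratic part of $U_t$ as $\int\psi^+\Sigma_t\psi^-$. The operator $\Sigma_t$ is a scalar Fourier multiplier. Indeed, frequency is conserved modulo a number at least $2\pi$, while $|\omega|<\pi$ on $\operatorname{supp}K_{-1}$.

Next we realize the Gaussian field in a test algebra. Take generators $\theta^\pm_v$, where $v$ labels a spin component and a site of a lattice in $\mathbb T$ with spacings in $[\frac12,1]$. Let $\mathbb E$ be the normalized Berezin integral with weight $e^{-\mathcal S}$, where $\mathcal S=2\sum_v\theta_v^+\theta_v^-$.

This functional is the expectation in the product state $\prod_v2^{-1/2}(1+\theta_v^-\theta_v^+)\Omega$, with $\Omega$ the vacuum. *It is therefore a contraction for the operator norm*, also as a partial expectation and on matrices.

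Let $\mathsf I$ be trigonometric interpolation, an isometry from functions on the lattice into $L^2(\mathbb T)$. Define
$$
(A_t\theta)^+=\sqrt2\,K_t|E|^{-1/2}\,\mathsf I\theta^+,\qquad(A_t\theta)^-=\sqrt2\,K_t|E|^{1/2}E^{-1}\,\mathsf I\theta^- .
$$
Then $A_t\theta$ has covariance $K_t^2/E$. More generally, if $\Gamma$ is the antisymmetric covariance matrix of $\theta$, then $A_t\Gamma\dot A_s^T$ is the covariance $K_t\dot K_s/E$.

### 6.2. Norms

Consider matrices with entries in a test algebra. If $X$ has row index $x\in\mathbb T$, and $\mathsf J$ has row and column indices in $\mathbb T$, set
$$
\|X\|_{[\ell]}=\sup_{1\le R\le\ell}\ \sup_{B_R}R^{-1}\|1_{B_R}X\|,\qquad\|\mathsf J\|_{(\ell)}=\sup_{O,O'}\Big(1+\frac{\operatorname{dist}(O,O')}\ell\Big)^{10}\|1_O\,\mathsf J\,1_{O'}\| .
$$
Here $B_R$ runs over balls of radius $R$, the sets $O,O'$ are measurable, and the operator norms refer to $L^2(\mathbb T)$. Splitting the intermediate variable at half the distance gives $\|\mathsf J\mathsf J'\|_{(\ell)}\le C\|\mathsf J\|_{(\ell)}\|\mathsf J'\|_{(\ell)}$.

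An *$\ell$-multiplier* is an operator whose symbol $a$ on $\mathbb R^4$ is supported in $\{|E|\le2/\ell\}$ and satisfies $|\partial^ja|\le C\ell^{|j|}$ for $|j|\le20$. Examples are $K_{t-1}$ and $\dot{\mathcal C}/\ell$.

**Lemma 6.1.** *Let $1\le\ell\le\beta$ and let $A$ be an $\ell$-multiplier. Then $\|A\|_{(\ell)}\le C$ and*
$$
\|AX\|_\infty+\|AX\|_{[\ell]}\le C\ell^{-1}\sup_{B_\ell}\|1_{B_\ell}X\| . \tag{6.2}
$$
*Consequently $\|A\mathsf JX\|_\infty+\|A\mathsf JX\|_{[\ell]}\le C\|\mathsf J\|_{(\ell)}\|X\|_{[\ell]}$.*

*Proof.* We work on $\mathbb R^4$. For $1\le R\le\ell$, the support of $a$ meets a ball of radius $1/R$ in a volume at most $CR^{-2}\ell^{-2}$. Majorize $1_{B_R}$ by a smooth bump and apply Schur's test in momentum space. This gives
$$
\|1_{B_R}A\|^2\le C\sup_p\int_{|E(p')|\le2/\ell}\frac{R^4\,dp'}{(1+R|p-p'|)^{10}}\le\frac{CR^2}{\ell^2}.
$$
By Plancherel, the kernel of $A$ has $L^2$-norm at most $C/\ell$.

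Let $y$ be the centre of the ball, or the point at which $AX$ is evaluated. Let $\varrho(x)=(1+|x-y|^2/\ell^2)^{10}$. Commuting $\varrho$ through $A$ only differentiates $a$, so both bounds hold for $A\varrho$ as well. Extend $X$ (anti)periodically. Then $\|\varrho^{-1}X\|\le C\sup_{B_\ell}\|1_{B_\ell}X\|$, and (6.2) follows.

The case $R=\ell$ shows that the blocks of $A$ between balls of radius $\ell$ decay with the power $20$. Schur's test then gives $\|A\|_{(\ell)}\le C$. The last claim follows by covering $\mathbb T$ with balls of radius $\ell$ between $\mathsf J$ and $X$. ∎

A *field at scale $\ell$* is an odd-valued function $\phi$ on $\mathbb T$, with the same components as $\psi$ and with spectrum in $\{|E|\le1/(2\ell)\}$. Its norm is
$$
\|\phi\|_\ell=\|\phi\|_\infty^\sharp+\sum_Gr_G\|D_G\phi\|_{[\ell]}^\sharp .
$$
A tuple of fields is *admissible* if their degrees in each group $G$ add up to at most $r_G^2$.

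For an antisymmetric kernel $w$ of even degree $n$, let $w'(\phi_2,\dots,\phi_n)$ and $w''(\phi_3,\dots,\phi_n)$ be the function and the matrix obtained by integrating the last variables against the fields. Let $|w|_\ell$ be the best constant in
$$
\|w''(\phi_3,\dots,\phi_n)\|^\sharp_{(\ell)}\le|w|_\ell\prod_i\|\phi_i\|_\ell,
$$
taken over all test algebras and all admissible tuples at scale $\ell$. Note that $\|\phi\|_\ell$ increases with $\ell$, while $|w|_\ell$ decreases.

By the chain rule, $D_Gw'=\sum_i\pm\,w''\,D_G\phi_i$, where the $i$-th term omits $\phi_i$ from $w''$. Here we used that the entries of $D_G\phi_i$ are even and hence central. Lemmas 3.3 and 6.1 now give the basic estimate: for an $\ell$-multiplier $A$ and an admissible tuple,
$$
\|A\,w'(\phi_2,\dots,\phi_n)\|_\ell\le Cn\,|w|_\ell\prod_i\|\phi_i\|_\ell . \tag{6.3}
$$

Suppose the generators $\theta$ form one group of weight $r$. Since $\dot A_t$ is $\ell^{1/2}$ times an $\ell$-multiplier composed with $\mathsf I$, the same lemmas give
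$$
\|\dot A_t\theta\|_\ell\le Cr\ell^{-1/2},\qquad\|A_t\theta\|_\ell\le\int_t^{t_*}\|\dot A_s\theta\|_{e^s}\,ds\le Cr\ell^{-1/2}. \tag{6.4}
$$

### 6.3. Fixing the Fermi surface

As in [FT90], rotation invariance reduces the renormalization to a shift of the chemical potential.

Fix a smooth radial function $\varsigma$ on $\mathbb R^4$, equal to $1$ for $|x|\le\frac18$ and to $0$ for $|x|\ge\frac14$. Let $B$ be a scalar convolution operator on $\mathbb T$. For $d\le\beta$ let $B_d$ have the kernel $\varsigma(x/d)B(x)$, and let $b_d$ be the Fourier transform of this kernel on $\mathbb R^4$. Put
$$B_*=\operatorname{Re}b_\beta(0,\sqrt{\mu_*}\,e_1).$$

**Lemma 6.2.** *Suppose that, as $L\to\infty$, the kernel of $B$ converges locally uniformly to a real $O(3)$-invariant function. Let $1\le\ell'\le\ell\le\beta$. Then $|B_*|\le C\|B\|_{(\ell')}$, and for all momenta $p$ of $\mathbb T$ with $|E(p)|\le1$,*
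$$
\ell\,\|K_{t-1}(B-B_*)\|_{(\ell)}+\frac{|\hat B(p)-B_*|}{|E(p)|}\le C\ell'\|B\|_{(\ell')}+\mathfrak e_L .
$$

*Proof.* Normalize $\|B\|_{(\ell')}=1$, and let $\ell'\le d\le\beta$. The operator $B_d$ is a superposition, of bounded total weight, of conjugates of $B$ by characters. Hence $\|B_d\|_{(\ell')}\le C$.

The kernel of $B-B_d$ vanishes for $|x|\le d/8$. Schur's test with cubes of side $d/100$ therefore gives
$$\|B-B_d\|_{(d)}\le C(\ell'/d)^{10}.$$

A kernel supported in $|x|\le\beta/4$ has comparable operator norms on $\mathbb T$ and on $\mathbb R^4$, as one sees by localizing to balls. Thus $|b_d|\le C$ and $|b_d-b_\beta|\le C(\ell'/d)^{10}$ on $\mathbb R^4$. Bernstein's inequality, applied to the dyadic differences of the $b_d$, gives
$$
|\partial^jb_d|\le C_j\,\ell'\,d^{|j|-1}\qquad(j\ne0).
$$

By assumption $b_\beta=B_*+\mathfrak e_L$ on $\{E=0\}$. Hence $|b_\beta-B_*|\le C\ell'|E|+\mathfrak e_L$. Since $|E|\ge\pi/\beta$ at the momenta of $\mathbb T$, this proves the pointwise bound.

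It also shows that $K_{t-1}(b_\ell-B_*)$ is $C\ell'/\ell+\mathfrak e_L$ times the symbol of an $\ell$-multiplier. Lemma 6.1 and the bound on $B-B_\ell$ finish the proof. ∎

For $n=2$, equation (6.1) reads $\dot\Sigma_t=B^t\pm\Sigma_t\dot{\mathcal C}\Sigma_t$, where $B^t$ is the loop term. Write $\Sigma_0=B^{\rm in}+\nu(u)$. We choose
$$
\nu(u)=-B^{\rm in}_*-\int_0^{t_*}B^s_*\,ds\mod u^{M+1}. \tag{6.5}
$$
At order $j$ the right side involves only $\nu_1,\dots,\nu_{j-1}$. So (6.5) defines real numbers $\nu_j$, continuous in $(W,\mu_*)$.

Each coefficient of $B^s$ is a finite sum of connected Feynman integrals with rapidly decreasing lines and vertices. By induction on the order, it converges as $L\to\infty$ to a real $O(3)$-invariant kernel, uniformly in $s$, $W$ and $\mu_*$. So Lemma 6.2 applies to it. With (6.5),
$$
\Sigma_t=B^{\rm in}-B_*^{\rm in}+\int_0^t(B^s-B^s_*)\,ds-\int_t^{t_*}B^s_*\,ds\pm\int_0^t\Sigma_s\dot{\mathcal C}_s\Sigma_s\,ds . \tag{6.6}
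$$

### 6.4. Bounds up to order $M$

Let a superscript $[j]$ denote the coefficient of $u^j$. For $0\le\rho\le8$ define
$$
N_2=\sum_{j\le M}\rho^j\sup_t\ell\,\|K_{t-1}\Sigma_t^{[j]}\|_{(\ell)},\qquad N_n=n^2\sum_{j\le M}\rho^j\sup_t\ell^{2-n/2}|w_n^{[j]}(t)|_\ell\quad(n\ge4).
$$

**Lemma 6.3.** *Let $y$ be a sufficiently large constant. If $\varepsilon M$ is small and $L$ is large, then*
$$
f:=\sum_{n\ge2}N_n\,(y^2M)^{n/2-1}\le Cy^2\varepsilon M .
$$

*Proof.* At $t=0$, Schur's test gives $n^2|w_n|_1\le(C\varepsilon)^{n/2-1}$ for $n\ge4$. Similarly $\|B^{\rm in}\|_{(1)}\le C\varepsilon$.

*The loop term.* Add to the test algebra a new group $\theta'$, a copy of $\theta$ with weight $\sqrt2$. Contraction with $\dot{\mathcal C}/2$ amounts to inserting the fields $A_t\theta'$ and $\dot A_t\theta'$ and applying $\mathbb E$ in $\theta'$. The enlarged tuple is admissible, so (6.4) gives
$$
|\langle\dot{\mathcal C},w\rangle|_\ell\le C\ell^{-1}|w|_\ell . \tag{6.7}
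$$

*The tree terms.* Antisymmetrization averages over the ways of distributing the $n$ variables between the two factors. There are two cases for the two free variables.

- If they lie in different factors, we obtain the matrix product $w_{n_1}''\dot{\mathcal C}w_{n_2}''$. The resulting constant is $C\ell|w_{n_1}|_\ell|w_{n_2}|_\ell$.
- They both lie in the first factor for a fraction at most $2n_1^2/n^2$ of the terms. Then $\dot{\mathcal C}w_{n_2}'$ is a field at scale $\ell$ inserted into $w_{n_1}''$, and admissibility is preserved. By (6.3) we obtain the same constant times $n_2$. The second factor is treated symmetrically.

Altogether,
$$
|\operatorname{Alt}(w_{n_1}\dot{\mathcal C}w_{n_2})|_\ell\le C\ell\,\frac{n_1n_2}n\,|w_{n_1}|_\ell\,|w_{n_2}|_\ell .
$$
A quadratic factor may be replaced by $K_{t-1}\Sigma_t$, since $K_{t-1}=1$ on the support of $\dot{\mathcal C}$.

*Degree $n\ge6$.* We integrate (6.1), using the monotonicity of $|\cdot|_\ell$ and the bound $\int_0^te^{(n/2-2)(s-t)}ds\le6/n$. This gives
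$$
N_n\le(C\varepsilon)^{n/2-1}+CnN_{n+2}+C\sum_{n_1+n_2=n+2}N_{n_1}N_{n_2}. \tag{6.8}
$$

*Degree $4$.* Here the tree terms apply the multiplier $Y_s=\pm\dot{\mathcal C}_s\Sigma_s$ to one variable of $w_4(s)$. We must avoid a factor $t_*$ in these terms.

Fix two fields at scale $e^t$, and let $\mathsf H_s=w_4''(s)$ at these fields for $s\le t$. For $s\le t-1$ the multiplier $Y_s$ annihilates both fields. Therefore
$$
\dot{\mathsf H}_s=Y_s^T\mathsf H_s+\mathsf H_sY_s+\mathsf G_s,
$$
where the integral of the norm of $\mathsf G_s$ contributes at most $Ct_*N_6+CN_2N_4$.

The $Y_s$ commute, so the equation is solved by the integrating factors $\exp\int_s^tY$. The integral $\int_s^tY$ is bounded in $\|\cdot\|_{(\ell)}$ by $CN_2$. Indeed, for the operator norm, each momentum lies in the support of $Y_s$ only for an interval of $s$ of length at most $1$. For sets at distance $d\ge\ell$, we use $\int_0^t(e^s/d)^{10}ds\le(\ell/d)^{10}$. Hence
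$$
N_4\le e^{CN_2}\big(C\varepsilon+Ct_*N_6+CN_2N_4\big). \tag{6.9}
$$

*Degree $2$.* By (6.7), $B^s$ is bounded in $\|\cdot\|_{(e^s)}$ by $Ce^{-s}N_4$. Multiply (6.6) by $K_{t-1}$ and apply Lemma 6.2. In the last integral only $s\ge t-2$ contributes. We obtain
$$
N_2\le C\varepsilon+Ct_*N_4+CN_2^2+\mathfrak e_L . \tag{6.10}
$$

*Conclusion.* We have $t_*\le M$, and only $n\le2M+2$ occurs. Summing (6.8)–(6.10) gives, for large $L$,
$$
f\le e^{Cf}\big(Cy^2\varepsilon M+Cy^{-2}f+Cf^2\big).
$$
Take $y$ with $Cy^{-2}\le\frac14$. Since $f$ is a polynomial in $\rho$ that vanishes at $\rho=0$, the claim follows by continuity. ∎

In particular $N_4\le C\varepsilon$. So (6.5) gives $|\nu(u)|\le C\varepsilon$ for $|u|\le8$, and we take $\nu=\nu(1)$ in Proposition 2.3. Equation (6.6) at $t=t_*$ and the pointwise bound of Lemma 6.2 give
$$
\sum_{j\le M}|\hat\Sigma_{t_*}^{[j]}(p)|\le C\varepsilon M\,|E(p)|\qquad(|E(p)|\le1). \tag{6.11}
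$$

## 7. Removing the first $M$ orders

The Polchinski flow can be generated by a change of variables. For real fields this is the transport map of Kim and Milman [KM12]; see also [BBD24]. We use a truncation of its Grassmann analogue.

### 7.1. The change of variables

Let $F_t=e^{U_t}$. The heat equation for $F_t$ gives
$$
\frac d{dt}F_t(A_t\theta)=\Big(\dot A_t\theta\cdot\nabla F_t-\tfrac12\dot{\mathcal C}\cdot\nabla^2F_t\Big)(A_t\theta).
$$
Since $\dot{\mathcal C}=2A_t\Gamma\dot A_t^T$, the right side is, up to sign,
$$e^{\mathcal S}\operatorname{div}\big(e^{-\mathcal S}\,\Gamma\dot A_t^T(\nabla F_t)(A_t\theta)\big).$$
So the density $e^{-\mathcal S}F_t(A_t\theta)$ is transported by the vector field $\pm\Gamma\dot A_t^T(\nabla U_t)(A_t\theta)$. The sign depends on the convention for Grassmann derivatives and plays no role.

The flow of this vector field is the formal power series defined by
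$$
\Phi_t=\theta\mp\int_t^{t_*}\Gamma\dot A_s^T(\nabla U_s)(\phi_s)\,ds,\qquad\phi_s=A_s\Phi_s . \tag{7.1}
$$
Let $\mathsf J_t=\partial\Phi_t/\partial\theta$. Berezin densities transform with the inverse Jacobian determinant, and $A_{t_*}=0$. Therefore, as formal power series,
$$
W_u(A_0\Phi_0)-\mathcal S(\Phi_0)+\mathcal S(\theta)-\log\det\mathsf J_0=U_{t_*}(0). \tag{7.2}
$$
The right side does not depend on $\theta$.

**Lemma 7.1.** *For small $\varepsilon M$ and large $\beta$,*
$$
\sum_{j\le M}8^j\|\phi_0^{[j]}\|_\infty\le C\sqrt M,\qquad\sum_{j\le M}8^j\Big(\|\mathsf J_0^{[j]}\|+\|(\mathsf J_0^{-1})^{[j]}\|+\|\Phi_0^{[j]}\|_\infty\Big)\le\beta^3 .
$$

*Proof.* Let $\theta$ form a single group of weight $r=\sqrt{2M+1}$. A term of order at most $M$ in (7.1) has degree at most $2M+1$. So all tuples that occur are admissible.

Put $F=\sum_{j\le M}\rho^j\sup_t\ell^{1/2}\|\phi_t^{[j]}\|_\ell$, and apply $A_t$ to (7.1). For $s\ge t$, the operator $e^{-s}A_t\Gamma\dot A_s^T$ is an $e^s$-multiplier. By (6.3), the term of degree $n$ in $U_s$ contributes at most
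$$
Ce^s\cdot e^{(n/2-2)s}N_n\cdot(e^{-s/2}F)^{n-1}=Ce^{-s/2}N_nF^{n-1}.
$$
Together with (6.4), this gives
$$F\le C\sqrt M+CF\sum_nN_nF^{n-2}.$$
For $y$ large, Lemma 6.3 and continuity in $\rho$ imply $F\le y\sqrt M$. This is the first bound.

It also follows that $K_{s-1}(\nabla^2U_s)(\phi_s)$ has $\sharp$-norm at most $Cfe^{-s}$, in the same sense of sums over orders. Now
$$\dot{\mathsf J}_s=\pm\Gamma\dot A_s^T(\nabla^2U_s)(\phi_s)A_s\,\mathsf J_s,\qquad \mathsf J_{t_*}=1.$$
In the Dyson series for $\mathsf J_0$ and for $\mathsf J_0^{-1}$, group the factors as $A_{s'}\Gamma\dot A_s^T(\nabla^2U_s)$. Each such group has norm at most $Cf$, since $|K_{s'}\dot K_s/E|\le Ce^s$. The unpaired factors $\dot A^T$ and $A$ at the two ends have norm at most $C\beta^{1/2}$.

Both series are therefore bounded in the $\sharp$-norm by $C\beta e^{Cft_*}\le\beta^2$. Lemma 3.3 then bounds $\Phi_0$. ∎

Let $\Phi$, $\mathsf J$ and $\widetilde{\mathsf J}$ be the Taylor polynomials of order $M$ of $\Phi_0$, $\mathsf J_0$ and $\mathsf J_0^{-1}$. Then $\mathsf J$ is the Jacobian matrix of $\Phi$. The polynomial $\widetilde{\mathsf J}\mathsf J-1$ contains only orders above $M$, so
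$$
\|\widetilde{\mathsf J}\mathsf J-1\|\le\beta^62^{-M}\qquad(|u|\le4). \tag{7.3}
$$

### 7.2. Locality

Divide $\mathbb T$ into blocks $\Delta$, each the product of $[0,\beta)$ with a cube of side between $\beta^2$ and $2\beta^2$. For a set $X$ of blocks let
$$\Omega(X)=\exp\big(3|X|+(\operatorname{diam}X)^{1/3}\big),$$
with the diameter measured in block units. For an element $F$ of the algebra put
$$
|F|_\Delta=\inf\Big\{\sum_{X\ni\Delta}\Omega(X)\|F_X\|:\ F=\sum_{X\ni\Delta}F_X,\ F_X\text{ depends only on variables in }X\Big\}.
$$
For a matrix, decompose each block $1_\Delta F1_{\Delta'}$ in this way with $X\ni\Delta,\Delta'$. Then sum over $\Delta'$ and take the supremum over $\Delta$. We call these the *local norms*. They are submultiplicative.

**Lemma 7.2.** *Let $|u|\le4$. Let $F$ be one of $\Phi_v$, $(A_0\Phi)(x)$, $\partial(A_0\Phi)(x)$, $\partial_u\mathsf J$, $\widetilde{\mathsf J}$ or $\widetilde{\mathsf J}\mathsf J-1$. In the first three cases take for $\Delta$ the block containing $v$ or $x$. For large $\beta$, the local norm of $F$ is at most $C\|F\|+e^{-\beta^{1/4}}$.*

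*Proof.* Each $F$ is a polynomial in $\theta$ of degree at most $4M+1$. It is a sum of at most $M^{CM}$ connected graphs, each with at most $CM$ lines and scale integrations.

Since $K$ is of Gevrey class $2$, every line is bounded by $\beta^Ce^{-c\sqrt{|x|/\beta}}$. Every vertex has weighted norm at most $C$. Hence the coefficients of $F$, with one index fixed, are absolutely summable against the weight $\exp((\operatorname{diam}/\beta)^{1/3})$. The sum is at most
$$(\beta M)^{CM}\le e^{CC_1\log^2\beta}.$$

Consider the terms that reach beyond $\Delta$ and its neighbours. They have diameter at least $\beta^2$ and meet at most $CM$ blocks. Their total contribution to the local norm is therefore at most $e^{-c\beta^{1/3}}$.

The remaining part involves at most $27$ blocks. Its operator norm is at most $\|F\|+e^{-c\beta^{1/3}}$. ∎

### 7.3. Proof of Proposition 2.3

For $C_1$ large, (7.3) and Lemma 7.2 show that $\widetilde{\mathsf J}\mathsf J-1$ has local norm at most $\frac12$ when $|u|\le4$. So $\mathsf J$ is invertible, and its inverse has local norm at most $C\beta^3$. Consequently
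$$
\log\det\mathsf J=\sum_\Delta\int_0^u\operatorname{tr}\big(1_\Delta\,\mathsf J^{-1}\partial_u\mathsf J\big)\,du .
$$
Define
$$
\mathcal A(u)=W_u(A_0\Phi)-\mathcal S(\Phi)+\mathcal S(\theta)-\log\det\mathsf J=\sum_\Delta\mathcal A_\Delta(u),
$$
where each term is assigned to the block of its first variable.

By Lemmas 7.1 and 7.2, the band-limited field $A_0\Phi$ and its derivatives have local norms at most $C\sqrt M$ at each point. So the series $W_u(A_0\Phi)$ converges in local norm when $\varepsilon M$ is small. A block has volume at most $C\beta^7$. Hence $\mathcal A_\Delta$ is analytic for $|u|\le4$, and
$$
|\mathcal A_\Delta(u)|_\Delta\le\beta^{20}
$$
for large $\beta$. The exponent here does not depend on $M$.

By (7.2), the Taylor polynomials of order $M$ of the $\mathcal A_\Delta$ add up to a number $\mathfrak a(u)$. It is bounded per unit volume, uniformly in $L$. By Cauchy's estimate, the Taylor remainders $\mathcal R_\Delta$ satisfy
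$$
|\mathcal R_\Delta(u)|_\Delta\le\beta^{20}2^{-M}\le\beta^{-10}\qquad(|u|\le2),
$$
where we now fix $C_1=50$. The smallness of $\varepsilon M$ is then the hypothesis $\varepsilon\log\beta\le c$.

Let $\varphi$ be an external Grassmann field. Berezin's formula for the change of variables $\theta\mapsto\Phi(\theta)$ gives the exact identity
$$
\big(\mu_{K_0^2/E}*e^{W_u+\mathcal E}\big)(\varphi)=e^{\mathfrak a(u)}\,\mathbb E\exp\Big(\sum_\Delta\mathcal R_\Delta+W_u(A_0\Phi+\varphi)-W_u(A_0\Phi)+\mathcal E(A_0\Phi+\varphi)\Big). \tag{7.4}
$$

We measure the dependence on $\varphi$ in the total variation norm with radius $\beta^{-10}$, with coefficients in operator norm. The points where $\varphi$ is evaluated are included in the sets $X$. For the moment we allow $\varepsilon\|\mathcal E\|_{\varepsilon^{-1/2}}\le\beta^{-10}$.

Every term of $W_u(A_0\Phi+\varphi)-W_u(A_0\Phi)$ contains a factor $\varphi$. So this difference and the term with $\mathcal E$ have local norm at most $C\beta^7M\beta^{-10}$ per block. The weight $\Omega$ controls the sum over the block to which a term is assigned, after its diameter term is halved. Equivalently, we measure diameters in units of eight blocks from now on.

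The state $\mathbb E$ is contractive, and on even elements it factorizes over disjoint sets of blocks. Thus (P2) applies to (7.4). It shows that the left side is $e^{\mathcal W}$, with $\mathcal W$ analytic in $\mathcal E$ and in $|u|<2$. The constant term per volume is bounded uniformly in $L$, and $\|\mathcal W\|_{\beta^{-10}}\le1$ for the stated weight. Setting $u=1$ proves everything except (2.3).

The bound on $\mathcal W$ gives $|\Sigma(p)|\le C\beta^{20}$ on the whole domain of $(u,\mathcal E)$. By Cauchy's estimate, an $\mathcal E$ as in the proposition changes $\Sigma(p)$ by at most $C\beta^{-10}$.

For $\mathcal E=0$ and $|E(p)|\le\frac14$, the Taylor coefficients of $\Sigma(p)$ in $u$ are the $\hat\Sigma_{t_*}^{[j]}(p)$. The orders above $M$ contribute at most $C\beta^{20}2^{-M}$ at $u=1$. Since $|E(p)|\ge\pi/\beta$, the bound (2.3) follows from (6.11). ∎

This completes the proof of Theorem 1.1.

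## Appendix A. Two dimensions

*Proof of Theorem 1.4.* The dimension enters the argument in the following places.

1. In Lemma 3.2, the exponent $5/3$ in the Neumann bound becomes $2$. This still dominates $\log n_j!$.
2. Lemma 4.1 uses that the range of Brownian motion has Lebesgue measure zero. This also holds in the plane.
3. The field now scales as $s^{-1}\psi(t/s^2,\mathbf x/s)$. For $q=1$ the proof of Lemma 5.1 gives the factor $C^ns^{4-n}s^{-(n-2)}$. This is the stated bound with $\kappa=2$.
4. In Lemma 6.1, the set $\{|E|\le2/\ell\}$ meets a ball of radius $1/R$ in a volume at most $CR^{-1}\ell^{-2}$, and the factor $R^4$ becomes $R^3$. The conclusion is unchanged.

Blocks contain fewer points than before, and the remaining steps are the same. ∎
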